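# Failure of quasisymmetric rigidity and of universality for smooth unimodal maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quasisymmetric rigidity and the universality of renormalization are known for interval maps whose critical points are integer powers of a smooth coordinate. We show that both fail if the power law has sufficiently different coefficients on the two sides of the critical point, even when the order and the ratio of the coefficients are fixed. This happens for every real order $\ell\ge2$, and so for maps of any prescribed finite smoothness with negative Schwarzian derivative. First, we construct topologically conjugate unimodal maps, with all periodic points repelling, whose conjugacy is not even Hölder. Second, we give two infinitely renormalizable maps of the same stationary type whose renormalizations stay a definite distance apart. For even $\ell$ the examples are polynomial on each side of the critical point.

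## 1. Introduction and statements of main results

Sullivan's rigidity programme asks whether topologically conjugate interval maps are quasisymmetrically conjugate. Clark and van Strien [CvS] proved this for $C^3$ maps under natural assumptions, one of which is that near each critical point $c$

$$f(x)=f(c)\pm\phi(x)^\ell,\tag{1.1}$$

with $\ell$ an integer and $\phi$ a $C^3$ diffeomorphism. The Feigenbaum–Coullet–Tresser universality of renormalization has been proved for critical points of the same kind.

Much of the real theory needs less than (1.1). The Koebe principle, the real bounds and the absence of wandering intervals use only that $f$ is a power law of the same order on both sides of $c$. One may therefore hope that (1.1) is a requirement of the complex methods only, and that rigidity and universality hold for all such non-flat critical points. We show that they do not.

**Theorem 1.1 (No quasisymmetric rigidity).** *For every $r$ there are an even integer $\ell>r$ and two $C^r$ unimodal maps $f,\tilde f$ with the following properties.*

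- *They have negative Schwarzian derivative and are polynomial on each side of the critical point $0$.*
- *On each side of $0$ they have order exactly $\ell$, and the ratio of the two one-sided $\ell$-th derivatives is the same for $f$ and $\tilde f$.*
- *All their periodic points are repelling.*

*The maps are topologically conjugate, but not quasisymmetrically conjugate.*

**Theorem 1.2 (No universality).** *For every $r$ there are two maps with the first two properties above which are infinitely renormalizable of the same stationary type, and whose $n$-th renormalizations are at uniform distance at least $1/10$ for every $n$. No conjugacy between them is differentiable at the critical point.*

These follow from Theorems A and B in Section 1.3, which hold for every real $\ell\ge2$.

### 1.1. Previous results

**1.1.1. Quasisymmetric rigidity.** For real quadratic polynomials this is due to Graczyk and Świątek [GS] and Lyubich [L1]. For real polynomials with real critical points of even order it is due to Kozlovski, Shen and van Strien [KSS], and the $C^3$ case is [CvS]. The counterexamples recalled in [CvS] come from a mismatch of critical orders or of parabolic points, or from circle diffeomorphisms. For piecewise expanding maps there are further obstructions, studied in [GRS].

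**1.1.2. Renormalization.** For even integer orders, convergence of renormalization was proved in increasing generality in [Su], [Mc] and [AL], and hyperbolicity in [L2]. Martens [Ma] constructed periodic points of renormalization for every real order. Gorbovickis and Yampolsky [GY] proved hyperbolicity for bounded type and orders close to an even integer.

**1.1.3. Asymmetric and discontinuous maps.** The maps in this paper are called *weakly symmetric* in [KvS]. Mestel and Osbaldestin [MO] studied period doubling for them. They found orbits of period two of the renormalization operator, one for each value of the asymmetry. That period two arises because period doubling exchanges the two sides of the critical point, and it is compatible with universality at fixed asymmetry. Our renormalization does not exchange the sides.

When the left and right *orders* differ, Kozlovski and van Strien [KvS] found non-universal, super-exponential period-doubling scalings. Absence of wandering intervals for asymmetric unimodal maps is proved in [OS]. For Lorenz maps, which are discontinuous, Martens and Winckler [MW] discovered that renormalization can be unstable inside a topological class; see also [MPW]. These are the closest precedents for Theorem 1.2. We know of no earlier counterexample to either principle in the weakly symmetric class.

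### 1.2. Necessity of assumptions

(i) Theorem 1.1 shows that hypothesis (1.1) of [CvS] cannot be replaced by its one-sided version, however large a finite smoothness is imposed. Our maps are $C^{\ell-1}$ with Lipschitz $(\ell-1)$-st derivative. If $f$ were $C^\ell$, the two coefficients would agree.

(ii) It is conjectured in [CvS] that conjugacies are differentiable at critical points with minimal $\omega$-limit set and bounded geometry. By Theorem 1.2, differentiability can fail in our class even for stationary combinatorics.

(iii) The theorems restrict the possible proofs of rigidity and universality for non-integer orders. An argument which uses only negative Schwarzian derivative and estimates such as $|f'(x)|\asymp|x|^{\ell-1}$, with unspecified constants, would apply to our examples. So no such argument exists.

(iv) We need the asymmetry to be large in terms of $\ell$. We do not decide the case of small asymmetry, nor that of symmetric critical points of non-integer order.

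### 1.3. Statement of the main theorems

**1.3.1. The class of maps.** Fix a real number $\ell\ge2$ and put $\beta=1/\ell$. For $0<\varepsilon<1$ let

$$P(x)=x^\ell\quad(x\ge0),\qquad P(x)=(|x|/\varepsilon)^\ell\quad(x\le0).$$

Let $\mathcal U=\mathcal U(\ell,\varepsilon)$ be the set of maps $f=\varphi\circ P$ of $[-\varepsilon,1]$ into itself. Here $\varphi$ is an increasing real-analytic diffeomorphism of $[0,1]$ onto an interval $[v,1]$, with $S\varphi\le0$.

Such a map has negative Schwarzian derivative, a minimum $v$ at $0$, and $f(-\varepsilon)=f(1)=1$. It is $C^r$ for every integer $r<\ell$. The ratio of its one-sided coefficients at $0$ is $\varepsilon^\ell$.

**1.3.2. Quasisymmetric rigidity.** Let $U,\tilde U$ be increasing real-analytic diffeomorphisms of $[0,1]$ with non-positive Schwarzian derivative. Consider the families

$$f_t=-t+(1+t)\,U\circ P,\qquad \tilde f_t=-t+(1+t)\,\tilde U\circ P,\qquad 0\le t\le\varepsilon .$$

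**Theorem A.** *There is $\varepsilon_0(\ell)>0$ such that the following holds for $\varepsilon<\varepsilon_0$. Suppose that $U'(1)>\tilde U'(1)\ge1/\ell$. Then there are $t,\tilde t$ arbitrarily close to $\varepsilon$ such that $f_t$ and $\tilde f_{\tilde t}$ have only repelling periodic points and are topologically conjugate, but the conjugacy $h$ with $h\circ f_t=\tilde f_{\tilde t}\circ h$ is not Hölder continuous. In particular, $h$ is not quasisymmetric.*

For Theorem 1.1 take $\tilde U(X)=X$ and $U(X)=X+\eta X(X-1)$ with $0<\eta<1$. Since $\eta$ may be small, the two maps can be taken arbitrarily close to each other.

**1.3.3. Universality.** Let $N\ge2$ and $\nu=N+3$. We call $f\in\mathcal U$ *renormalizable of type $N$* if there is $b\in(0,1)$ such that, with $T=[-\varepsilon b,b]$:

- $f^\nu(T)\subset T$, $f^\nu(b)=b$ and $f^\nu(0)<0$;
- $f(T)$ and $f^{N+2}(T)$ lie to the left of $0$, and $f^2(T),\dots,f^{N+1}(T)$ lie to the right of $0$.

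The renormalization $\mathcal Rf(x)=f^\nu(bx)/b$ again belongs to $\mathcal U(\ell,\varepsilon)$, because the orbit of $f(T)$ passes through the decreasing branch exactly twice. We call $b=b(f)$ the *scaling factor*.

**Theorem B.** *There are $\varepsilon_0(\ell)>0$ and $\theta(\ell)>0$ such that for each $\varepsilon<\varepsilon_0$ there is $N$ with the following property. The family $-t+(1+t)P$ contains a map $f$ which is infinitely renormalizable of stationary type $N$. For this map and $\tilde f=\mathcal Rf$:*

1. *$\|\mathcal R^nf-\mathcal R^n\tilde f\|_\infty\ge1/10$ for all $n\ge0$;*
2. *$b(\mathcal R^nf)\ge\varepsilon^{1-\theta}$ for even $n$, and $b(\mathcal R^nf)\le\varepsilon^{1+\theta}$ for odd $n$;*
3. *no conjugacy between $f$ and $\tilde f$ is differentiable at $0$.*

## 2. Ingredients of the paper and a sketch of the proof

**2.1. Amplifying a ratio of exponents.** Suppose that the critical point lands on a repelling periodic orbit. After a small change of parameter, the return map near $0$ rescales to approximately $c-P$. We choose $c$ so that the critical point escapes.

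The rate of escape is about $\log c+E$, where $E=\log(1/\varepsilon)/(\ell-1)$. The combinatorics makes this rate a prescribed multiple of the logarithm of the old multiplier. But the logarithm of the multiplier of the new fixed point is about $(1-\beta)\log c$, without the term $E$.

So in passing from the old orbit to the new one we rescale and then subtract a large constant. This increases the ratio between the values for $f$ and for $\tilde f$, and repeating the step makes the ratio unbounded. Rescaling near a Misiurewicz parameter goes back to Eckmann and Epstein [EE]. Building examples by successive perturbations of such parameters is in the spirit of Hofbauer and Keller [HK].

**2.2. Two regimes of renormalization.** The critical value is at distance about $\varepsilon$ from $0$. If $b\ll\varepsilon$, the diffeomorphic part of $\mathcal Rf$ is almost affine. If $b\gg\varepsilon$, the interval $T$ is long compared with its distance to the critical value, and the diffeomorphic part of $\mathcal Rf$ is almost an $\ell$-th power.

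In the second case the fixed point $1$ of $\mathcal Rf$ is more strongly repelling, which makes the next scaling factor smaller. For a suitable $N$ the two regimes alternate.

Section 3 collects standard tools. Sections 4 and 5 prove Theorems A and B, and are independent of each other.

## 3. Preliminary definitions and some tools

A *homterval* is an open interval none of whose iterates contains $0$. The *mirror image* of $x\ne0$ is the other point with the same value of $P$. An open interval $V\ni0$ whose endpoints are mirror images is *nice* if the orbit of $\partial V$ never enters $V$. The first entry map to a nice interval $V$ sends each component of its domain which does not contain $0$ diffeomorphically onto $V$.

We write $\mathcal Ng=g''/g'$, so that $\mathcal N(g\circ h)=(\mathcal Ng\circ h)\,h'+\mathcal Nh$.

We use the following facts from [dMvS, Chapters II–IV], for $f\in\mathcal U$.

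- **Singer's theorem.** If $f'(1)>1$, every non-repelling periodic orbit attracts $0$.
- **Mañé's theorem.** If all periodic points are repelling, $f$ is uniformly expanding along orbits which avoid a given neighbourhood of $0$.
- **Koebe principle.** Suppose $f^n|_T$ is a diffeomorphism and $f^n(T)$ contains a $1$-scaled neighbourhood of $f^n(W)$, where $W\subset T$. Then $T$ contains a $\delta_0$-scaled neighbourhood of $W$, with $\delta_0>0$ universal.
- **Kneading theory.** Suppose two maps in $\mathcal U$ have no homtervals and the same non-periodic critical itinerary. Then they are conjugate, by a unique homeomorphism, and it preserves itineraries.

If $Sg\ge0$ on an open interval $J$, then $|g'|^{-1/2}$ is positive and concave. Hence

$$|\mathcal Ng(x)|\le 2/\operatorname{dist}(x,\partial J).\tag{3.1}$$

**Lemma 3.1.** *Let $f\in\mathcal U$ have only repelling periodic points. Then $f$ has no homterval in each of the following cases.*

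*(a) The orbit of $f(0)$ stays away from $0$.*

*(b) There are nice intervals $V_k$ shrinking to $0$, with eventually periodic endpoints, such that $V_k$ contains a $1$-scaled neighbourhood of a first return domain $V_k'\ni0$.*

*Proof.* Let $W$ be a maximal homterval. As all periodic points are repelling, the iterates of $W$ are pairwise disjoint and contain no eventually periodic point. By Mañé's theorem they accumulate at $0$.

We claim that, for infinitely many $n$, some interval containing $W$ is mapped by $f^n$ diffeomorphically onto a $1$-scaled neighbourhood of $f^n(W)$. In case (a), pull back a fixed neighbourhood of $0$ which misses the postcritical set. In case (b), let $n$ be the first entry time of $W$ into $V_k'$. This iterate is composed of the first entry to $V_k$ and non-central returns to $V_k$, so it extends to a diffeomorphism onto $V_k$.

By the Koebe principle, the $\delta_0$-scaled neighbourhood of $W$ is a homterval. This contradicts maximality. ∎

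## 4. Failure of quasisymmetric rigidity

Throughout this section $E=\log(1/\varepsilon)/(\ell-1)$.

### 4.1. The model return map

**Lemma 4.1.** *Let $y_1=c\ge4$, and suppose that*

$$c-2P(y_j)\le y_{j+1}\le c-\tfrac12P(y_j)\qquad(1\le j<n).\tag{4.1}$$

*Then $y_j\le-c$ for $j\ge2$. Put $g_1=\log c+E$ and $g_j=\ell^{1-j}(\log|y_j|+\ell E)$ for $j\ge2$. Then*

$$|g_j-g_i|\le2\ell^{1-i}\qquad(1\le i\le j\le n).$$

*Proof.* Inductively $P(y_j)\ge c^\ell\ge4c$, so $\frac14P(y_j)\le-y_{j+1}\le2P(y_j)$. For $j\ge 2$ we have $\log P(y_j)+\ell E=\ell(\log|y_j|+\ell E)$, while $\log P(y_1)+\ell E=\ell g_1$. Thus $|g_{j+1}-g_j|\le\ell^{-j}\log4$ for all $j\ge1$. Now sum. ∎

Let $F_c=c-P$. By Lemma 4.1 the limit

$$G(c)=\lim_{n\to\infty}\ell^{1-n}\log|F_c^n(0)|$$

exists and is continuous for $c\ge4$, and $|G(c)-\log c-E|\le2$.

The function $G$ is strictly increasing. Indeed, for $c'>c$, induction on $j\ge2$ gives $|F_{c'}^j(0)|\ge(c'/c)^{\ell^{j-1}}|F_c^j(0)|$. So $G^{-1}$ is defined on $[E+4,\infty)$.

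The map $F_c$ has a unique positive fixed point $y$. It satisfies $c/2\le y^\ell\le c$ and has multiplier $-\ell y^{\ell-1}$. For $g\ge E+4$ put

$$\mu(g)=\log(\ell y^{\ell-1}),\qquad\text{where }c=G^{-1}(g).$$

Then

$$\Big|\frac{\mu(g)}{1-\beta}-(g-E)\Big|\le C_1:=2+\log2+2\log\ell .\tag{4.2}$$

Let $M=2C_1$, so that $M>8$. From now on $\varepsilon$ is so small that $E\ge24M$.

**Lemma 4.2.** *For each $K>1$ there is $g\ge E+M$ with $\mu(Kg)/\mu(g)>\min(K^2,2K)$.*

*Proof.* Put $g_0=E+M$. For $K\ge2$, (4.2) gives

$$\frac{\mu(Kg_0)}{\mu(g_0)}\ge\frac{Kg_0-E}{3M}\ge\frac{KE}{6M}\ge4K .$$

For $1<K<2$ choose $j$ with $2\le K^j<4$. Then $\mu(K^jg_0)/\mu(g_0)\ge4K^j>K^{2j}$. So one of the $j$ ratios $\mu(K^{i+1}g_0)/\mu(K^ig_0)$, $0\le i<j$, exceeds $K^2$. ∎

### 4.2. The inductive step

We call $(t_0,\tilde t_0)$ a *marked pair* if the following hold.

- The maps $f_{t_0}$ and $\tilde f_{\tilde t_0}$ have the same critical itinerary, and the critical orbits do not return to $0$.
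- For some $m$ and $s$, the points $p=f_{t_0}^m(0)$ and $\tilde p=\tilde f_{\tilde t_0}^m(0)$ are repelling fixed points of the $s$-th iterates, with multipliers $\lambda$ and $\tilde\lambda$.
- Either $t_0=\tilde t_0=\varepsilon$ and $p=\tilde p=1$; or $\lambda,\tilde\lambda<0$, the function $t\mapsto f_t^m(0)-p_t$ changes sign at $t_0$, and the corresponding function for $\tilde f$ changes sign at $\tilde t_0$.

Here $p_t$ is the continuation of $p$. The two functions are real-analytic, so these zeros are isolated. Put $\chi=\log|\lambda|$ and $\tilde\chi=\log|\tilde\lambda|$, and call $\chi/\tilde\chi$ the *ratio* of the pair.

By Singer's theorem and Lemma 3.1(a), the two maps of a marked pair have no homtervals and are conjugate.

**Proposition 4.3.** *Let $(t_0,\tilde t_0)$ be a marked pair with ratio $K>1$. Arbitrarily close to it there is a marked pair with ratio at least $\min(K^2,2K)$.*

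*Moreover, each of the two new maps has a nice interval $V$, as short as we wish, bounded by a periodic point and its mirror image, which contains a $1$-scaled neighbourhood of a first return domain $V'\ni0$.*

*Proof.* We describe the construction for $f$. For $\tilde f$ we use the points and intervals which correspond under the conjugacy, and the same integers. Smallness conditions are imposed on both maps.

**Step 1. A branch of the first entry map.** Since $f_{t_0}$ has no homtervals, preimages of $0$ are dense, and the lengths of the monotone branches of $f_{t_0}^k$ tend to zero.

Periodic points accumulate at $0$. To see this, take a neighbourhood $V_0$ of $0$ which misses the postcritical set, and pull it back to a preimage $z\neq0$ of $0$ close to $0$. This gives a short interval in $V_0$ which is mapped diffeomorphically onto $V_0$, and so contains a periodic point.

Let $\zeta$ be the contracting local inverse of $f^s$ at $p$. Choose a point $z$ close to $p$ with $f^k(z)=0$. If $t_0=\varepsilon$, choose $z$ so that its orbit reaches $0$ through the right branch only.

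Take a periodic orbit which passes very close to $0$. Its point with the least value of $P$, together with the mirror image of that point, bounds a nice interval $V$. We take $V$ so short that it stays away from the postcritical set, from the neighbourhoods of the orbit of $p$ used by $\zeta$, and from $z,\dots,f^{k-1}(z)$. Let $J\ni z$ be the interval mapped by $f^k$ onto $V$.

Finally choose $z_0\in V$ with $z_0<0$ and $f^{k_0}(z_0)=0$ for some $k_0$. All these objects have continuations for $t$ near $t_0$. We usually omit the subscript $t$.

Put $J_N=\zeta^N(J)$. Let $J_N^*$ be the pullback of $J_N$ by the local inverse of $f^{m-1}$ near $f(0)$. Then

$$H=f^{\,m-1+sN+k}:J_N^*\to V$$

is a branch of the first entry map to $V$. We use only those $N$ for which $H$ is decreasing. If $\lambda<0$, this fixes the parity of $N$. If $t_0=\varepsilon$, it holds for all $N$.

The interval $J_N$ lies at distance $\asymp|\lambda_t|^{-N}$ from $p_t$. By the last condition in the definition of a marked pair, for large $N$ there is a parameter interval along which $f_t^m(0)$ crosses $J_N$ from one end to the other. These parameter intervals tend to $t_0$ as $N\to\infty$.

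**Step 2. The return map.** For such parameters the first return map on the central domain $V'=f^{-1}(J_N^*)$ is $F=H\circ\varphi\circ P$, where $f=\varphi\circ P$. It has a maximum at $0$, and maps $\partial V'$ to the left endpoint of $V$.

The map $\Psi=H\circ\varphi$ consists of $N$ iterates of a uniformly expanding map and a bounded number of other $C^2$ diffeomorphisms. Hence $D=|\Psi'(0)|\asymp|\lambda_t|^N$, and

$$\Big|\log\frac{\Psi'(X)}{\Psi'(X')}\Big|\le C\,|\Psi(X)-\Psi(X')| ,\tag{4.3}$$

where $C$ does not depend on $N$, $t$ or $V$. We take $V$ so short that $C|V|\le\log2$.

Let $Y=D^{1/(\ell-1)}$, $\hat F(y)=YF(y/Y)$ and $c=\hat F(0)$. By (4.3),

$$c-2P(y)\le\hat F(y)\le c-\tfrac12P(y)\qquad\text{on }YV'.\tag{4.4}$$

Also by (4.3), if $N\to\infty$ while $c$ converges to $c_*$, then $\hat F\to F_{c_*}$ in $C^1$ on compact sets. Note that $|V'|\to0$ as $N\to\infty$, which gives the last assertion of the proposition.

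When $c>0$, the map $F$ has a unique fixed point $p'$ in the right half of $V'$, and its multiplier is negative. Let $z'$ be the point near $z_0$ with $f^{k_0}(z')=p'$. Then $z'\to z_0$ as $N\to\infty$.

**Step 3. The new parameter.** Take $g$ from Lemma 4.2 and put $\xi=g/\tilde\chi$. For large $n$ choose $N$, of the required parity, with $N=(\ell-1)\ell^{n-1}\xi+O(1)$. Then, as $n\to\infty$,

$$\ell^{1-n}\log Y\longrightarrow\xi\chi=Kg\quad\text{for }f,\qquad \ell^{1-n}\log Y\longrightarrow\xi\tilde\chi=g\quad\text{for }\tilde f.\tag{4.5}$$

Both limits are at least $E+M$.

Since $F(0)$ crosses $V$, there is a parameter interval on which $c\ge4$, which begins with $c=4$ and ends with $F(0)\in\partial V$. Write $y_j=\hat F^j(0)$.

Consider first the parameter with $c=4$. As long as the orbit is defined, (4.4) and Lemma 4.1 show that $P(y_j)$, for $j<n$, and $|y_n|$ are at most $4\exp(\ell^{n-1}(E+4))$. By (4.5) this is $o(Y)$. On the other hand, $P$ is at least a constant times $Y$ on $\partial(YV')$. So $F^n(0)$ is defined and $z'<F^n(0)<0$.

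Now move the parameter until, for the first time, one of $F(0),\dots,F^n(0)$ reaches $\partial V$. Before that moment the first $n-1$ of these points lie in $V'$, which is compactly contained in $V$. So it is $F^n(0)$ that reaches $\partial V$, and it does so at the left endpoint.

Thus the analytic function $F^n(0)-z'$ takes both signs. Let $t_1$ be a zero at which it changes sign. At $t_1$ the critical orbit lands on $p'$, and the difference between the relevant iterate of $0$ and $p'$ changes sign.

The itinerary of $0$ at $t_1$ is determined by three pieces of data: the itinerary of the branch $H$; the signs $+,-,\dots,-$ of $F(0),\dots,F^n(0)$; and the itinerary of $z_0$ up to time $k_0$, after which the orbit stays on the orbit of $p'$. It is therefore the same for $f_{t_1}$ and $\tilde f_{\tilde t_1}$.

**Step 4. The new multipliers.** At $t_1$ we have $|y_n|=Y|z'|$. In the notation of Lemma 4.1, (4.5) gives $g_n\to Kg$. In particular $c$ stays bounded as $n\to\infty$.

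Let $c_*$ be a limit of these values of $c$. For fixed $i$, the points $y_i$ converge to $F_{c_*}^i(0)$. Let $n\to\infty$ and then $i\to\infty$ in the inequality $|g_n-g_i|\le2\ell^{1-i}$. This gives $G(c_*)=Kg$.

Hence $c\to G^{-1}(Kg)$, and $\log|F'(p')|\to\mu(Kg)$. For $\tilde f$ the corresponding limit is $\mu(g)$. Both limits are positive by (4.2). So for large $n$ the pair $(t_1,\tilde t_1)$ is marked, and by Lemma 4.2 its ratio exceeds $\min(K^2,2K)$. ∎

### 4.3. Proof of Theorem A

At $t=\tilde t=\varepsilon$ both critical points land on the fixed point $1$. Its multipliers are $(1+\varepsilon)\ell U'(1)$ and $(1+\varepsilon)\ell\tilde U'(1)$. So this is a marked pair with ratio greater than $1$.

Applying Proposition 4.3 repeatedly, we obtain marked pairs $(t_k,\tilde t_k)$ with ratios $K_k\to\infty$. Let $p_k,\tilde p_k$ be their periodic points, and $V_k,\tilde V_k$ their nice intervals, chosen with lengths tending to zero.

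We make each step so small that the parameters converge to some $(t,\tilde t)$, and that for every $k\ge1$ the following open conditions hold for $f=f_t$ and $\tilde f=\tilde f_{\tilde t}$.

- The first $k$ symbols of the critical itineraries are those of stage $k$.
- The points $p_k,\tilde p_k$ persist with their itineraries, and the ratio of the logarithms of the moduli of their multipliers is at least $K_k/2$.
- The intervals $V_k,\tilde V_k$ and their central domains persist, with the properties in Proposition 4.3.

Then $f$ and $\tilde f$ have the same critical itinerary. Their critical points are recurrent and not periodic, so they are not attracted to periodic orbits. By Singer's theorem all periodic points are repelling. By Lemma 3.1(b) there are no homtervals. Hence $f$ and $\tilde f$ are conjugate by a unique homeomorphism $h$, and $h(p_k)=\tilde p_k$.

Let $\lambda_k,\tilde\lambda_k$ be the multipliers of $p_k,\tilde p_k$. Take a backward orbit $x_j$ which converges to $p_k$ under the local inverse branch. Then

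$$|x_j-p_k|\asymp|\lambda_k|^{-j},\qquad |h(x_j)-\tilde p_k|\asymp|\tilde\lambda_k|^{-j}.$$

So any Hölder exponent of $h$ is at most $2/K_k$, for every $k$. Thus $h$ is not Hölder. Since quasisymmetric homeomorphisms of an interval are Hölder, $h$ is not quasisymmetric. ∎

## 5. Failure of universality

### 5.1. Two classes of maps

Put $\gamma=\ell-1-\beta\ge\frac12$ and $\tau=\log(3/2)/\log\ell$. Fix $\sigma>0$ and $\delta>0$ with

$$\sigma(\ell+2)\le\min\Big(\frac\beta2,\frac{\gamma\tau}4\Big),\qquad \delta=\min\Big(\frac1{48},\frac{\sigma\log\ell}{2\gamma}\Big).$$

Let

$$N=\Big\lfloor(\gamma-\sigma)\frac{\log(1/\varepsilon)}{\log\ell}\Big\rfloor,\qquad\text{so that}\qquad \ell^N\asymp\varepsilon^{\sigma-\gamma},\quad e^{\delta N}\le\varepsilon^{-\sigma/2}.$$

Among the maps $f=\varphi\circ P\in\mathcal U$ with $v=f(0)<0$ we distinguish two classes.

- $f\in\mathcal A$ if $|\mathcal N\varphi|\le\delta$ on $[0,1]$.
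- $f\in\mathcal B$ if there is $a\in[\varepsilon^\sigma,\delta]$ with $\big|\mathcal N\varphi(X)-\frac{\ell-1}{X+a}\big|\le\frac{\delta}{X+a}$ on $[0,1]$.

In this section all constants depend only on $\ell$. The symbol $o(1)$ refers to $\varepsilon\to0$, uniformly on $\mathcal A\cup\mathcal B$. Write

$$d=\varphi'(0),\qquad \psi=\varphi^{-1},\qquad \omega(X)=\frac{X\varphi'(X)}{\varphi(X)-v}.$$

The inverse branches of $f$ are $g_R=\psi^\beta$ and $g_L=-\varepsilon\psi^\beta$. They have positive Schwarzian derivative on $(v,1)$.

**Lemma 5.1.** *For $f\in\mathcal A\cup\mathcal B$,*

$$\varphi(X)-v\le2X,\qquad \varphi'\ge d/2,\qquad 2^{-\ell}\varepsilon^{\sigma\ell}\le d\le2,\qquad|\mathcal N\varphi|\le\ell\varepsilon^{-\sigma}.$$

*If $f\in\mathcal A$, then $d\asymp1$ and $e^{-\delta}\le\omega\le e^\delta$. If $f\in\mathcal B$, then $\omega\ge1$, and $\omega(X)\ge3/2$ for $X\ge1/8$.*

*Proof.* The mean of $\varphi'$ is $1-v\in[1,1+\varepsilon]$. In $\mathcal A$ the derivative varies by a factor at most $e^\delta$, which gives all the claims.

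In $\mathcal B$ the function $\varphi$ is convex, and $\varphi'\le d\,(2/a)^\ell$. This gives everything except the last bound. For $X'\le X$ we have

$$\varphi'(X')\le\varphi'(X)\Big(\frac{X'+a}{X+a}\Big)^{\ell-1-\delta}.$$

Integrating over $X'\in[0,X]$ gives $\omega(X)\ge(\ell-\delta)X/(X+a)$. This is at least $3/2$ when $X\ge1/8$. ∎

### 5.2. One step of renormalization

Let $f\in\mathcal A\cup\mathcal B$ be renormalizable of type $N$, with interval $T=[-\varepsilon b,b]$. Put $x_0=0$ and $x_{j+1}=g_R(x_j)$.

**Lemma 5.2.** *For small $\varepsilon$ the following hold.*

1. *$\varepsilon/3\le|v|\le\varepsilon$.*
2. *$x_j\ge(\varepsilon/6)^\beta$ for $j\ge1$, and $x_j\ge1/4$ for $j\ge j_0$, where $j_0=O(\log\log(1/\varepsilon))$.*
3. *$b=o(1)$, $b^\ell\le\psi(b)=o(1)$, and $\psi(b)\sup|\mathcal N\varphi|=o(1)$.*

*Proof.* By Lemma 5.1, $g_R(x)\ge((x-v)/2)^\beta$. As $\beta\le1/2$, this gives $2x_1\ge|v|^\beta$ and $2x_{j+1}\ge(2x_j)^\beta$. Hence $2x_j\ge|v|^{\beta^j}$.

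Since $f^{N+1}(0)>0$, we have $f^2(0)\ge x_{N-1}$. Therefore

$$|v|=\varepsilon g_R(f^2(0))\ge\varepsilon x_N\ge\tfrac\varepsilon2|v|^{\beta^N}.$$

As $\beta^N\log(1/\varepsilon)\to0$, this proves (1). Statement (2) follows from the same inequalities.

Since $f(T)$ lies to the left of $0$, we have $b^\ell\le\psi(0)\le2\varepsilon/d$. So $b\le C\varepsilon^{\beta-\sigma}$, and

$$\psi(b)\le2(b+\varepsilon)/d\le C\varepsilon^{\beta-\sigma(\ell+1)}.$$

Thus $\psi(b)\sup|\mathcal N\varphi|\le C\varepsilon^{\beta/2}$, which proves (3). ∎

In particular $T\subset(v,1)$, and

$$\varphi'=(1+o(1))\,d\qquad\text{on }[0,\psi(b)].\tag{5.1}$$

**Proposition 5.3.** *Put $\rho=b/\varepsilon$ and $\Lambda=\ell^{N+1}\prod_{j=0}^N\omega(\psi(x_j))$. Then*

$$\rho^{\ell-1}(1+\rho)^{1-\beta}\asymp Q:=\varepsilon^{-\gamma}\Lambda^{-1}d^{-1-\beta}.\tag{5.2}$$

*Moreover $\mathcal Rf=\varphi_1\circ P$, where*

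$$\mathcal N\varphi_1(X)=\frac{\ell-1+o(1)}{X+a_1}+o(1),\qquad a_1\asymp\frac{(1+\rho)^{1-\beta}}{\rho}.\tag{5.3}$$

*Proof.* Let $\Gamma=g_L\circ g_R^N$. It is defined on $(v,1)$ and has positive Schwarzian derivative.

The interval $g_L(T)$ is contained in $[-\varepsilon\psi(b)^\beta,0]$, which has length $o(\varepsilon)$. By (3.1) and Lemma 5.2(1), $|\mathcal N\Gamma|\le C/\varepsilon$ there. So $\Gamma'=(1+o(1))\Gamma'(0)$ on that interval.

We have

$$g_R'(x)=\frac{\beta\,g_R(x)}{(x-v)\,\omega(\psi(x))},\qquad |g_L'|=\varepsilon g_R'.$$

Multiplying along $x_0,\dots,x_N$ gives

$$|\Gamma'(0)|=\Lambda^{-1}\,\frac{\varepsilon\,x_{N+1}}{|v|}\prod_{j=1}^N\frac{x_j}{x_j-v}\asymp\Lambda^{-1}.$$

Here we used Lemma 5.2 and the fact that $N\varepsilon^{1-\beta}\to0$.

Let $w=f^\nu(0)\in[-\varepsilon b,0)$. Then $f(T)=[v,\varphi(b^\ell)]=\Gamma(g_L([w,b]))$. Put $u_0=\psi(w)^\beta$ and $u_1=\psi(b)^\beta$. Comparing lengths, we obtain

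$$d\,b^\ell\asymp\Lambda^{-1}\varepsilon\,(u_1-u_0).$$

Now $w-v\asymp\varepsilon$ and $b-w\asymp b$. So by (5.1),

$$u_0\asymp d^{-\beta}\varepsilon^\beta,\qquad u_1-u_0\asymp d^{-\beta}\,b\,(b+\varepsilon)^{\beta-1}.$$

This proves (5.2). It also shows that $a_1:=u_0/(u_1-u_0)$ has the size stated in (5.3).

Define $u(X)=-\Gamma^{-1}(\varphi(b^\ell X))/\varepsilon$. This is an increasing diffeomorphism of $[0,1]$ onto $[u_0,u_1]$, and $\varphi_1(X)=\varphi(u(X)^\ell)/b$. By the distortion estimates above, $u'=(1+o(1))(u_1-u_0)$. Hence

$$\frac{u'}{u}=\frac{1+o(1)}{X+a_1},\qquad |\mathcal Nu|\le b^\ell\sup|\mathcal N\varphi|+\frac C\varepsilon\cdot\varepsilon u'=o(1).$$

Finally,

$$\mathcal N\varphi_1=\mathcal N\varphi(u^\ell)\,\ell u^{\ell-1}u'+(\ell-1)\frac{u'}u+\mathcal Nu .$$

The first term is at most $2\ell\,\psi(b)\sup|\mathcal N\varphi|=o(1)$ in absolute value. This proves (5.3). ∎

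**Proposition 5.4.** *There is $\theta>0$ such that the following holds for small $\varepsilon$ and $f$ renormalizable of type $N$.*

1. *If $f\in\mathcal A$, then $b\ge\varepsilon^{1-\theta}$ and $\mathcal Rf\in\mathcal B$.*
2. *If $f\in\mathcal B$, then $b\le\varepsilon^{1+\theta}$ and $\mathcal Rf\in\mathcal A$.*

*Proof.* (1) By Lemma 5.1 and the choice of $N$,

$$C^{-1}\varepsilon^{-\sigma/2}\le Q\le C\varepsilon^{-3\sigma/2}.$$

So $\rho\asymp Q^{1/(\ell-\beta)}$ by (5.2). Since $3/2\le\ell-\beta\le\ell$, this gives

$$C^{-1}\varepsilon^{-\sigma/(2\ell)}\le\rho\le C\varepsilon^{-\sigma}.$$

Hence $a_1\asymp\rho^{-\beta}$ lies in $[\varepsilon^\sigma,\delta]$. By (5.3), $\mathcal Rf\in\mathcal B$.

(2) For $j\ge j_0$ we have $\psi(x_j)\ge x_j/2\ge1/8$. So $\Lambda\ge\ell^N(3/2)^{N-j_0}$ by Lemma 5.1. Using the lower bound for $d$, we obtain

$$Q\le\varepsilon^{(\gamma-\sigma)\tau-\sigma(\ell+2)+o(1)}\le\varepsilon^{\gamma\tau/5}.$$

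So $\rho\asymp Q^{1/(\ell-1)}$ is at most a positive power of $\varepsilon$, and $a_1\asymp1/\rho\to\infty$. By (5.3), $\mathcal N\varphi_1=o(1)$. Thus $\mathcal Rf\in\mathcal A$. ∎

### 5.3. Proof of Theorem B

The maps $-t+(1+t)P$, $0\le t\le\varepsilon$, form a continuous family of $C^1$ unimodal maps. It joins a map whose critical point is fixed to a map with two full branches. Such a family realizes every admissible kneading sequence, and hence every infinite sequence of renormalization types [dMvS, Sections II.4 and II.5].

Our type $N$ is admissible: in the usual notation for maps with a maximum, it is the type of the periodic itinerary $RL^NRC$. So the family contains a map $f$ which is infinitely renormalizable of stationary type $N$.

The diffeomorphic part of $f$ is affine, so $f\in\mathcal A$. By Proposition 5.4, $\mathcal R^nf$ lies in $\mathcal A$ for even $n$ and in $\mathcal B$ for odd $n$. The same proposition gives statement (2).

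In $\mathcal A$ we have $\varphi(1/2)-v\ge(1-v)/(1+e^\delta)$, so $\varphi(1/2)\ge0.49-\varepsilon$. In $\mathcal B$ we have $\omega\ge3/2$ on $[1/2,1]$, so $\varphi(1/2)-v\le2^{-3/2}(1-v)$ and $\varphi(1/2)\le0.36$. Since $\mathcal R^n\tilde f=\mathcal R^{n+1}f$, statement (1) follows.

Write $b_n=b(\mathcal R^nf)$ and $v_n=\mathcal R^nf(0)$. Then $f^{\nu^n}(0)=b_0\cdots b_{n-1}v_n$ tends to $0$, and

$$\frac{\tilde f^{\,\nu^n}(0)}{f^{\nu^n}(0)}=\frac{b_n}{b_0}\cdot\frac{v_{n+1}}{v_n}.$$

By Lemma 5.2(1), the last factor lies in $[1/3,3]$. So this quotient is at least $\varepsilon^{1-\theta}/(3b_0)$ for even $n$, and at most $3\varepsilon^{1+\theta}/b_0$ for odd $n$. For small $\varepsilon$ it therefore has no limit.

A conjugacy sends the critical orbit of $f$ to that of $\tilde f$. If it were differentiable at $0$, the quotient would converge to its derivative. This proves (3). ∎

For even $\ell$, both $f$ and $\mathcal Rf$ are polynomial on each side of $0$. Theorem 1.2 follows.

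## 6. Table of notation

| Symbol | Meaning | Section |
|---|---|---|
| $P$, $\varepsilon$, $\beta$, $\mathcal U$ | power law, asymmetry, $1/\ell$, class of maps | 1.3 |
| $\mathcal R$, $b$, $\nu$ | renormalization, scaling factor, period | 1.3 |
| $\mathcal N$ | nonlinearity | 3 |
| $E$, $G$, $\mu$ | escape constant, escape rate, logarithm of the model multiplier | 4 |
| $\mathcal A$, $\mathcal B$ | almost affine and almost power-law classes | 5.1 |
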